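\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\Xf}{X_{\mathrm{free}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\title{The spectrum of deformed sums of independent random matrices\\ at the optimal logarithmic scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We locate the spectrum of a deformed sum of independent $d\times d$ Hermitian random matrices. Let $\sigma^2$ be its matrix variance, $v^2$ the norm of the covariance of its entries and $R$ a bound on the non-Gaussian summands. We prove that there is no outlier with respect to the associated free model as soon as $v\sqrt{\log d}+R\log d\ll\sigma$. Both powers of the logarithm are optimal. In particular every centered Gaussian matrix has expected norm at most $2\sigma+Cv\sqrt{\log d}$. The proof resembles, in operator form, the path counting which D.~F\'eral and S.~P\'ech\'e applied to traces of high powers of deformed Wigner matrices.
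\end{abstract}

\section{Introduction: setting and results}

This paper deals with the eigenvalues of a deterministic matrix perturbed by a noise whose entries may be inhomogeneous and dependent. The model is the $d\times d$ matrix
\[
X=A+Y,\qquad Y=\sum_j g_jB_j+\sum_i Z_i,
\]
where both sums are finite and\\
(i) $A$ and the $B_j$ are deterministic and Hermitian, and the $g_j$ are real standard Gaussian variables,\\
(ii) the $Z_i$ are centered Hermitian random matrices with $\|Z_i\|\le R$ almost surely ($R=0$ if there are none),\\
(iii) all the $g_j$ and $Z_i$ are independent.\\
Writing $\|\cdot\|_2$ for the Hilbert--Schmidt norm, we set
\[
S(M)=\E[YMY],\qquad \sigma^2=\|S(I)\|,\qquad v^2=\sup_{B\in M_d(\C),\ \|B\|_2\le1}\E|\Tr(YB)|^2 .
\]
Thus $v^2$ is the norm of the covariance matrix of the entries. For a Wigner matrix it is of order $\sigma^2/d$.

Choose Hermitian matrices $A_1,\dots,A_m$ with $S(M)=\sum_\alpha A_\alpha MA_\alpha$. Let $\FF$ be the full Fock space over $\C^m$, with vacuum $\Omega$ and left creation operators $\ell_\alpha$, so that $\ell_\alpha^*\ell_\beta=\delta_{\alpha\beta}$. The \emph{free model} is the operator on $\C^d\otimes\FF$ given by
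\[
\Xf=A+\ell+\ell^*,\qquad \ell=\sum_\alpha A_\alpha\otimes\ell_\alpha .
\]
Here and below a matrix $M$ is identified with $M\otimes1$. We denote by $\Sigma$ the spectrum of $\Xf$. It depends only on $A$ and $S$, and $\|\Xf-A\|\le2\sigma$.

Let us recall what is known. When $Y$ is a Wigner matrix and $A$ is a constant matrix of rank one, the largest eigenvalue was determined, together with its fluctuations, by F\'eral and P\'ech\'e \cite{FP}. For deformed matrices with a variance profile we refer to \cite{GHLZ}. If $Y$ has independent Gaussian entries, Bandeira and van Handel \cite{BvH} showed that $\E\|Y\|\le(2+\epsilon)\sigma+C_\epsilon v\sqrt{\log d}$. Without independence of the entries, the matrix Bernstein inequality \cite{Tr1} only gives $\sigma\sqrt{\log d}+R\log d$. The parameter $v$ was used in \cite{BB} to remove the first logarithm. The general theory is due to Bandeira, Boedihardjo and van Handel in the Gaussian case, and to Brailovskaya and van Handel for bounded summands.

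\begin{theo}\label{known}\cite{BBvH,BrvH} With probability at least $1-1/d$, every eigenvalue of $X$ is at distance at most
\[
C\big(\sigma^{1/2}v^{1/2}(\log d)^{3/4}+v(\log d)^{1/2}+\sigma^{2/3}R^{1/3}(\log d)^{2/3}+R\log d\big)
\]
from $\Sigma$.
\end{theo}

This excludes outliers when $v(\log d)^{3/2}+R(\log d)^2\ll\sigma$. The reverse inclusion was obtained in \cite{BCSvH} under the same condition. For the extreme eigenvalues, Tropp \cite{Tr2} recently proved a one-sided comparison of $X$ with a Gaussian matrix which only requires $R\log d\ll\sigma$. That comparison leaves the condition on $v$ unchanged and does not concern the gaps inside the spectrum.

It is asked in \cite[Section 8]{BBvH} whether the general theory can be refined so as to reach the power $\sqrt{\log d}$ that holds for independent entries. Our main result answers this question, for the whole spectrum and without any Gaussian assumption.

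\begin{theo}\label{main}
There is a universal constant $C$ such that, for all $s\ge1$ and with $\Delta=v\sqrt s+Rs$,
\[
\Prob\Big[\spec(X)\not\subset\Sigma+C\big(\sqrt{\sigma\Delta}+\Delta\big)[-1,1]\Big]\le d\,e^{-s}.
\]
\end{theo}

Hence there is no outlier as soon as $v\sqrt{\log d}+R\log d\ll\sigma$. We show in Section~\ref{sec:sharp} that neither power of $\log d$ can be lowered. For the norm of the noise, we can state a more explicit result.

\begin{theo}\label{norm}
For every integer $p\ge1$,
\begin{equation}\label{moment}
\big(\E\Tr Y^{2p}\big)^{1/2p}\le d^{1/2p}\Big(2\sqrt{\sigma^2+p(2v^2+R^2)}+pR\Big).
\end{equation}
Consequently, with $L=\log(ed)$ and a universal constant $C$,
\[
\E\|Y\|\le2\sigma+C\big(v\sqrt L+\sqrt{\sigma RL}+RL\big).
\]
\end{theo}

For $R=0$ this extends the bound of \cite{BvH} to every Gaussian matrix. The reverse inclusion turns out to need no condition involving the dimension.

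\begin{theo}\label{reverse}
For every $\delta\in(0,1)$ there is $\gamma>0$, depending only on $\delta$, with the following property. If $\sigma\le1$ and $v+R\le\gamma$, then $\Prob[\dist(\lambda,\spec(X))>\delta]\le\delta$ for each $\lambda\in\Sigma$.
\end{theo}

We now consider sequences of models indexed by $d\to\infty$, such that
\begin{equation}\label{hyp}
\sigma\le1,\qquad v\sqrt{\log d}+R\log d\to0 .
\end{equation}

\begin{cor}\label{twosided}
Assume \eqref{hyp}. The following limits hold in probability.
\begin{itemize}
\item[(a)] $\lambda_{\max}(X)-\max\Sigma\to0$. If $\|A\|$ is bounded, the Hausdorff distance between $\spec(X)$ and $\Sigma$ tends to $0$.
\item[(b)] If $\E Y^2=I$ and $A=\theta uu^*$, with $u$ a unit vector and $\theta\ge0$ fixed, then $\lambda_{\max}(X)$ tends to $\theta+1/\theta$ if $\theta>1$, and to $2$ if $\theta\le1$.
\end{itemize}
\end{cor}

\begin{cor}\label{strong}
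Let $Y_1,\dots,Y_r$ be independent centered models satisfying \eqref{hyp} and $\E Y_j^2=I$. Let $s_1,\dots,s_r$ be a free semicircular family. Almost surely, for every noncommutative polynomial $P$,
\[
\limsup_{d\to\infty}\|P(Y_1,\dots,Y_r)\|\le\|P(s_1,\dots,s_r)\|.
\]
\end{cor}

\begin{rem}
The discussion in \cite[Section 8]{BBvH} also proposes the stronger inequality $\E\|X\|\le\|\Xf\|+Cv\sqrt{\log d}$ for Gaussian $X$. Theorem~\ref{norm} proves it when $A=0$ and $\|\Xf\|=2\sigma$, for instance when $\E Y^2=\sigma^2I$. We do not prove it in general. Theorem~\ref{main} gives it with the error $\epsilon\sigma+C\epsilon^{-1}v\sqrt{\log d}$, for any $\epsilon\in(0,1)$.
\end{rem}

Our argument resembles the method of \cite{FP}, which goes back to \cite{SS,Sos}. There, a term in the trace of a high power is coded by a trajectory $x(t)$ on the half-line, which goes up when an edge is opened and down when one is closed. Closing the edges in the reverse order of their opening produces the main term, which depends only on the deformation and on the variance. The other closings are controlled by the height: each costs a factor of order $x(t)$ divided by the dimension. Our model has no edges to count. It has a similar trajectory, and the role of the count is played by an operator inequality in which the cost is $x(t)(2v^2+R^2)$.

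Several tools are borrowed. The levels are those of the Hoeffding--Efron--Stein decomposition \cite{ES}. The splitting of a multiplication operator into three parts is standard in quantum probability \cite{Me}, and so is the estimation of creation operators from their commutation relations \cite{BS}. Lemma~\ref{exchange} is a relative of the bounds on a single crossing in \cite{BB,BBvH}. The relation $\ell^*M\ell=S(M)$ is the one that defines the Toeplitz algebras of \cite{Pi}, and the factorization \eqref{factor} is in the spirit of \cite{Le}. What we add is that the true noise satisfies this relation up to an error linear in the level, and that the spectrum is stable under such an error.

Section~\ref{sec:core} deduces Theorem~\ref{main} from two propositions. Section~\ref{sec:term} introduces the levels. The first proposition and Theorem~\ref{norm} are proved in Section~\ref{sec:traces}, and the second proposition in Section~\ref{sec:gap}. Theorem~\ref{reverse} is proved in Section~\ref{sec:rev} and the corollaries in Section~\ref{sec:cor}. Inner products are antilinear in the first variable, $C$ denotes universal constants, and
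\[
\nu^2=2v^2+R^2 .
\]

\section{Scheme of the proof}\label{sec:core}

It suffices to prove the three theorems when there is no Gaussian part. Indeed, replace each $g_j$ by $K^{-1/2}$ times a sum of $K$ independent signs. This preserves $S$, $\sigma$, $v$ and $\Sigma$. As $K\to\infty$, the new bound on the summands tends to $R$, and the matrices converge in law and in moments. The exceptional events in Theorems~\ref{main} and \ref{reverse} are open, so the estimates pass to the limit (after halving $\gamma$).

From now on $Y=\sum_{i=1}^NZ_i$. We regard $X$ and $Y$ as bounded multiplication operators on $\HH=\C^d\otimes L^2$, where $L^2$ is the space of square integrable functions of $Z_1,\dots,Z_N$.

\begin{prop}\label{closing}
There is an orthogonal decomposition $L^2=\bigoplus_{k\ge0}\LL_k$, where $\LL_0$ consists of the constants, with the following properties. Put $\HH_k=\C^d\otimes\LL_k$. Then $Y=c+c^*+\Lambda$, where $c\HH_k\subset\HH_{k+1}$, $\Lambda=\Lambda^*$ and $\Lambda\HH_k\subset\HH_k$. Moreover, for all $f\in\HH_k$, $M\in M_d(\C)$ and $w\in\C^d$,
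\begin{itemize}
\item[(a)] $\|\Lambda f\|\le kR\|f\|$,
\item[(b)] $\|(c^*Mc-S(M))f\|\le k\nu^2\|M\|\|f\|$,
\item[(c)] the scalar function $w^*cf$ has $L^2$ norm at most $v\sqrt{k+1}\,\|w\|\|f\|$.
\end{itemize}
\end{prop}

We call $k$ the \emph{level}. Taking $M=I$ in (b) bounds $c$ on $\HH_k$ by $\sqrt{\sigma^2+k\nu^2}$. Therefore
\begin{equation}\label{an}
\|Yf\|\le a_n\|f\|\quad\text{for }f\in\HH_0\oplus\dots\oplus\HH_{n-1},\qquad a_n:=2\sqrt{\sigma^2+n\nu^2}+nR .
\end{equation}

\begin{prop}\label{gap}
Let $\KK$ be a Hilbert space and $b$ a bounded operator on $\C^d\otimes\KK$ such that
\begin{equation}\label{approx}
\|b^*Mb-S(M)\|\le\kappa\|M\|\qquad\text{for all }M\in M_d(\C).
\end{equation}
If $t>0$ and $\kappa\log(e+\sigma/t)\le t^2/100$, then $\spec(A+b+b^*)\subset\Sigma+[-t,t]$.
\end{prop}

Assuming these two results, we prove Theorem~\ref{main} in three steps. We may suppose that $\Delta>0$. Set
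\[
k=\lceil s\rceil+3,\quad \Delta'=v\sqrt k+Rk,\quad t=200\big(\sqrt{\sigma\Delta'}+\Delta'\big),\quad n=\lceil41k(1+\sigma/t)\rceil .
\]
Note that $\Delta'\le5\Delta$, and that $y:=\Delta'(1+\sigma/t)/t\le1/100$. We have $n\le42k(1+\sigma/t)$, $k\nu^2\le2\Delta'^2$ and $\log(e+\sigma/t)\le1+\sigma/t$. It follows that
\begin{equation}\label{choice}
n\nu^2\log(e+\sigma/t)\le84y^2t^2\le\frac{t^2}{100},\qquad nR\le42yt\le t,\qquad a_n\le2(\sigma+t).
\end{equation}

\medskip\noindent\textit{First step: an operator which is free above level $n$.}
Cutting $X$ off at level $n$ could create eigenvalues in the gaps of $\Sigma$. We continue it freely instead. Let
\[
\widehat\HH=\HH_0\oplus\dots\oplus\HH_{n-1}\oplus(\HH_n\otimes\FF),
\]
where $\HH_n$ is identified with $\HH_n\otimes\Omega$. Define $b=c$ and $\widehat\Lambda=\Lambda$ on $\HH_j$ for $j<n$. On $\HH_n\otimes\FF=\C^d\otimes\LL_n\otimes\FF$, define $b=\sum_\alpha A_\alpha\otimes1\otimes\ell_\alpha$ and $\widehat\Lambda=0$. Put
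\[
H=A+b+b^*+\widehat\Lambda .
\]
The operator $b$ sends the summands of $\widehat\HH$ into mutually orthogonal subspaces, each invariant under constant matrices. So $b^*Mb$ is block diagonal, and it equals $S(M)$ on the last summand. By Proposition~\ref{closing}, \eqref{approx} holds with $\kappa=n\nu^2$, and $\|\widehat\Lambda\|\le nR$. Proposition~\ref{gap} and \eqref{choice} then give
\begin{equation}\label{spH}
\spec(H)\subset\Sigma+[-2t,2t].
\end{equation}

\medskip\noindent\textit{Second step: short trajectories do not distinguish $X$ from $H$.}
Fix a unit vector $\psi\in\HH_0$. Iterate $n$ times Duhamel's formula
\[
e^{i\tau X}=e^{i\tau A}+i\int_0^\tau e^{i(\tau-\tau')X}Ye^{i\tau'A}\,d\tau' .
\]
This writes $e^{i\tau X}\psi$ as the sum $\psi_n(\tau)$ of the terms with fewer than $n$ factors $Y$, plus a remainder. The remainder is an integral, over a simplex of volume $|\tau|^n/n!$, of products containing $n$ factors $Y$.

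The unitaries $e^{i\tau'A}$ preserve the levels. Hence in all these terms each factor $Y$ acts on a vector of level less than $n$. On such vectors $Y$ coincides with $H-A$ and satisfies \eqref{an}. The expansion of $e^{i\tau H}\psi$ therefore has the same partial sum $\psi_n(\tau)$, and both remainders have norm at most $(a_n|\tau|)^n/n!\le(ea_n|\tau|/n)^n$. Since $n\ge e^3a_nk/t$, we obtain
\begin{equation}\label{speed}
\|e^{i\tau X}\psi-\psi_n(\tau)\|\le e^{-n},\quad\|e^{i\tau H}\psi-\psi_n(\tau)\|\le e^{-n}\qquad\text{for }|\tau|\le ek/t .
\end{equation}

\medskip\noindent\textit{Third step: counting the outliers.}
Consider the high power
\[
h(x)=\Big(\frac{\sin(ex/t)}{ex/t}\Big)^k=\int\hat h(\tau)e^{i\tau x}\,d\tau ,
\]
where $\hat h$ is supported in $[-ek/t,ek/t]$. We have
\begin{equation}\label{hbounds}
\int_{\mathbb R}h^2\le\frac{\pi t}{e},\qquad\int_{|x|\ge t}h^2\le2te^{-2k},\qquad\int_{|x|\le t}h^2\ge\frac{t}{3\sqrt k}.
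\end{equation}
The first bound is the value of the integral for $k=1$. The second uses $|h(x)|\le(t/e|x|)^k$. The third follows from $(\sin y/y)^{2k}\ge1-ky^2/3\ge2/3$ for $|y|\le k^{-1/2}$.

For real $\lambda$, let $\Phi(\lambda)=\int\hat h(\tau)e^{-i\tau\lambda}\psi_n(\tau)\,d\tau$. By Plancherel's identity and \eqref{speed}, the functions $\lambda\mapsto h(X-\lambda)\psi$ and $\lambda\mapsto h(H-\lambda)\psi$ are both within $e^{-n}\sqrt{\pi t/e}$ of $\Phi$ in $L^2(d\lambda)$. Let $O=\{\lambda:\dist(\lambda,\Sigma)\ge3t\}$. By \eqref{spH}, \eqref{hbounds} and the spectral theorem,
\[
\int_O\|h(H-\lambda)\psi\|^2d\lambda\le2te^{-2k}.
\]
As $n\ge k$, the triangle inequality yields
\[
\int_O\|h(X-\lambda)\psi\|^2d\lambda\le\big(\sqrt2+2\sqrt{\pi/e}\big)^2te^{-2k}\le16te^{-2k}.
\]
Let $\Pi$ be the spectral projection of $X$ on $\{x:\dist(x,\Sigma)\ge4t\}$. For such $x$ we have $[x-t,x+t]\subset O$. So the last integral is at least $t\|\Pi\psi\|^2/(3\sqrt k)$, and
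\[
\|\Pi\psi\|^2\le48\sqrt k\,e^{-2k}\le e^{3-k}\le e^{-s}.
\]
Now $\Pi$ is the multiplication by the corresponding spectral projection of the random matrix $X$. Summing over an orthonormal basis of $\HH_0=\C^d$, we find that the expected number of eigenvalues at distance at least $4t$ from $\Sigma$ is at most $de^{-s}$. Since $4t\le4000(\sqrt{\sigma\Delta}+\Delta)$, Theorem~\ref{main} follows. $\square$

\section{Terminology: levels and steps}\label{sec:term}

Let $\mathsf E_i$ be the operator which integrates out $Z_i$, and let $\mathsf F_i=1-\mathsf E_i$. These are commuting orthogonal projections. For $J\subset\{1,\dots,N\}$, let $\LL_J$ be the range of $\prod_{i\in J}\mathsf F_i\prod_{i\notin J}\mathsf E_i$. The indices in $J$ are said to be \emph{open}; they play the role of the edges that have been opened and not yet closed. We set $\LL_k=\bigoplus_{|J|=k}\LL_J$, so that $\sum_i\mathsf F_i=k$ on $\LL_k$.

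The operator $Z_i$ commutes with $\mathsf E_j$ for $j\ne i$, and $\mathsf E_iZ_i\mathsf E_i=0$ because $Z_i$ is centered. Hence $Y=c+c^*+\Lambda$ with
\[
c=\sum_iZ_i\mathsf E_i,\qquad c^*=\sum_i\mathsf E_iZ_i,\qquad\Lambda=\sum_i\mathsf F_iZ_i\mathsf F_i .
\]
An \emph{up step} $c$ opens an index, a \emph{down step} $c^*$ closes one, and a \emph{flat step} $\Lambda$ reads again an index that is already open. The operator $\Lambda$ preserves each $\C^d\otimes\LL_J$, where it is a sum of $|J|$ terms of norm at most $R$. This proves point (a) of Proposition~\ref{closing}.

For each $i$, choose an orthonormal basis $(\varphi_\alpha)_{\alpha\in T_i}$ of the real span of the real and imaginary parts of the entries of $Z_i$. We take the finite index sets $T_i$ to be disjoint. The $\varphi_\alpha$ are real and centered, and $Z_i=\sum_{\alpha\in T_i}\varphi_\alpha A_\alpha$ with $A_\alpha$ Hermitian. Then $S(M)=\sum_\alpha A_\alpha MA_\alpha$, and we use this family to define $\Xf$. The definition of $v$ and its dual form read
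\begin{equation}\label{v}
\sum_\alpha|\Tr(A_\alpha B)|^2\le v^2\|B\|_2^2,\qquad\Big\|\sum_\alpha x_\alpha A_\alpha\Big\|_2^2\le v^2\sum_\alpha|x_\alpha|^2 .
\end{equation}
For $\alpha\in T_i$, put $\partial_\alpha f=\mathsf E_i(\varphi_\alpha f)$. Then $c=\sum_\alpha A_\alpha\partial_\alpha^*$, and
\begin{equation}\label{ccr}
\partial_\alpha\partial_\beta^*=\delta_{\alpha\beta}\mathsf E_i\ \ (\alpha,\beta\in T_i),\qquad
\partial_\alpha\partial_\beta^*=\partial_\beta^*\partial_\alpha\ \ (\alpha\in T_i,\ \beta\in T_j,\ i\neq j).
\end{equation}
Finally, Bessel's inequality gives $\sum_{\alpha\in T_i}\|\partial_\alpha f\|^2\le\|\mathsf F_if\|^2$. Thus, for $f$ of level $k$,
\begin{equation}\label{bessel}
\sum_\alpha\|\partial_\alpha f\|^2\le k\|f\|^2 .
\end{equation}

\section{Traces of high powers of $Y$}\label{sec:traces}

\subsection{The cost of closing in the wrong order}

The following inequality is the only place where the interplay between two different indices has to be estimated.

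\begin{lemma}\label{exchange}
Let $\KK$ be a Hilbert space, $f_\alpha,g_\alpha\in\C^d\otimes\KK$ and $M\in M_d(\C)$. Then
\[
\Big|\sum_{\alpha,\beta}\langle f_\beta,A_\alpha MA_\beta\,g_\alpha\rangle\Big|\le v^2\|M\|\Big(\sum_\alpha\|f_\alpha\|^2\Big)^{1/2}\Big(\sum_\alpha\|g_\alpha\|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $f_\beta(x)\in\KK$, $1\le x\le d$, for the coordinates of $f_\beta$, and similarly for $g_\alpha$. The sum equals
\[
\sum_{x,y,y',x'}\ \sum_{\alpha,\beta}A_\alpha(x,y)M(y,y')A_\beta(y',x')\,\langle f_\beta(x),g_\alpha(x')\rangle .
\]
We sum over $\alpha$ and $\beta$ first. Define $U_{xx'},V_{xx'}\in\C^d\otimes\KK$ by
\[
U_{xx'}(y')=\sum_\beta A_\beta(x',y')f_\beta(x),\qquad V_{xx'}(y)=\sum_\alpha A_\alpha(x,y)g_\alpha(x').
\]
Since $A_\beta$ is Hermitian, the sum is $\sum_{x,x'}\langle U_{xx'},M^{T}V_{xx'}\rangle$, and the transpose satisfies $\|M^T\|=\|M\|$. The second inequality of \eqref{v} remains true for coefficients in $\KK$, as one sees in an orthonormal basis. Applying it for each fixed $x'$, we get
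\[
\sum_{x,x'}\|V_{xx'}\|^2\le v^2\sum_{x'}\sum_\alpha\|g_\alpha(x')\|^2=v^2\sum_\alpha\|g_\alpha\|^2 .
\]
In the same way $\sum_{x,x'}\|U_{xx'}\|^2\le v^2\sum_\beta\|f_\beta\|^2$. The Cauchy--Schwarz inequality concludes.
\end{proof}

\paragraph{End of the proof of Proposition \ref{closing}.}
By \eqref{ccr},
\[
c^*Mc-S(M)=-\sum_i\E[Z_iMZ_i]\,\mathsf F_i+\sum_{\alpha,\beta}A_\alpha MA_\beta\,\partial_\beta^*\partial_\alpha-\sum_i\sum_{\alpha,\beta\in T_i}A_\alpha MA_\beta\,\partial_\beta^*\partial_\alpha .
\]
The term $S(M)$ corresponds to closing the index that has just been opened. The three operators on the right preserve $\HH_k$, and we bound them there.

The first one acts on $\C^d\otimes\LL_J$ as a sum of $k$ matrices of norm at most $R^2\|M\|$. For the second one, let $f,g\in\HH_k$ and apply Lemma~\ref{exchange} to $f_\beta=\partial_\beta f$ and $g_\alpha=\partial_\alpha g$. By \eqref{bessel} its norm is at most $kv^2\|M\|$. For the third one, apply the lemma for each $i$, with the vectors indexed outside $T_i$ set to zero. This bounds the associated form by
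\[
v^2\|M\|\sum_i\|\mathsf F_if\|\|\mathsf F_ig\|\le kv^2\|M\|\|f\|\|g\| .
\]
Point (b) is proved.

For (c), note that $w^*cf\in\LL_{k+1}$, and let $g\in\LL_{k+1}$. Then $\langle g,w^*cf\rangle=\sum_\alpha\langle\partial_\alpha g,w^*A_\alpha f\rangle$. The first inequality of \eqref{v}, used pointwise with $B=fw^*$, gives $\sum_\alpha\|w^*A_\alpha f\|^2\le v^2\|w\|^2\|f\|^2$. We conclude with \eqref{bessel} and the Cauchy--Schwarz inequality. $\square$

\subsection{Proof of Theorem \ref{norm}}

Let $(e_x)$ be the canonical basis of $\HH_0=\C^d$. The vector $Y^je_x$ has level at most $j$. Hence \eqref{an} gives
\[
\E\Tr Y^{2p}=\sum_x\|Y^pe_x\|^2\le d\,a_p^{2p},
\]
which is \eqref{moment}.

For the second assertion we may assume $\sigma>0$. Put $\beta=\nu^2/\sigma+R$, so that $a_p\le2\sigma+p\beta$. For $p\ge L$ we have $d^{1/2p}\le1+L/p\le2$. If $\beta L\le\sigma$, take $p=\lceil\sqrt{\sigma L/\beta}\,\rceil\ge L$. Then
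\[
\E\|Y\|\le2\sigma+2\sigma L/p+2p\beta\le2\sigma+6\sqrt{\sigma\beta L}.
\]
If $\beta L>\sigma$, take $p=\lceil L\rceil$. Both $\sigma$ and $\nu\sqrt L$ are at most $\sqrt{\sigma\beta L}$, so that $\E\|Y\|\le2a_p\le C(\sqrt{\sigma\beta L}+RL)$. In both cases we conclude because $\sigma\beta=2v^2+R^2+\sigma R$. $\square$

\section{Stability of the free spectrum}\label{sec:gap}

The aim of this section is to prove Proposition~\ref{gap}. For $z\notin\Sigma$, let $G=G(z)$ and $W=W(z)$ be the compressions to $\C^d\otimes\Omega$ of $(z-\Xf)^{-1}$ and of $|z-\Xf|^{-2}$. The function $G$ is analytic, $W$ is positive definite, $G(\bar z)=G(z)^*$ and $W(\bar z)=W(z)$. Moreover
\[
\|G\|\le\dist(z,\Sigma)^{-1},\qquad\|W\|\le\dist(z,\Sigma)^{-2},\qquad\im G=-(\im z)W .
\]
We use the matrix Dyson equation (see \cite{Le,HT}): the matrix $G$ is invertible and
\begin{equation}\label{mde}
G^{-1}=z-A-S(G).
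\end{equation}
Let us recall why. If the words of the Fock space are sorted by their last letter, the compression of $\Xf$ to the complement of $\C^d\otimes\Omega$ splits into $m$ copies of $\Xf$. Copy number $\alpha$ is attached to the vacuum through $A_\alpha$. So \eqref{mde} is the Schur complement formula when $z$ is not real. The identity $(z-A-S(G))G=I$ then extends to $\C\setminus\Sigma$ by continuity.

Taking imaginary parts in \eqref{mde} and dividing by $\im z$, we obtain
\begin{equation}\label{P}
(G^*)^{-1}WG^{-1}=I+S(W)=:P,\qquad\|P\|\le1+\sigma^2\|W\| .
\end{equation}
This also extends by continuity to real $z\notin\Sigma$.

\begin{lemma}\label{apriori}
Let $b$ satisfy \eqref{approx}, and let $z\notin\Sigma$ be such that $\kappa\|W\|\le1/2$. Put $K(z)=b^*Gb-S(G)$. Then $z-A-b-b^*+K(z)$ is invertible, and its inverse $Q(z)$ satisfies
\[
\|Q(z)\|\le16\,\big(1+\sigma^2\|W\|\big)^{3/2}\|W\|^{1/2}.
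\]
\end{lemma}

\begin{proof}
Let $D(z)=G(z)^{-1}-b$. By \eqref{mde},
\begin{equation}\label{factor}
z-A-b-b^*+K(z)=(G^{-1}-b^*)\,G\,(G^{-1}-b)=D(\bar z)^*\,G\,D(z).
\end{equation}
Write $\|\xi\|_W=\|W^{1/2}\xi\|$. By \eqref{P} and \eqref{approx},
\begin{equation}\label{lyap}
\|G^{-1}\xi\|_W^2=\langle\xi,P\xi\rangle,\qquad\|b\xi\|_W^2\le\langle\xi,P\xi\rangle-\tfrac12\|\xi\|^2 .
\end{equation}
In particular $\|b\xi\|_W^2\le(1-\frac1{2\|P\|})\|G^{-1}\xi\|_W^2$. Thus $bG$ is a strict contraction for the norm $\|\cdot\|_W$, and $D(z)=(1-bG)G^{-1}$ is invertible. Next, \eqref{lyap} gives for $\xi\ne0$
\[
\|D(z)\xi\|_W\ge\frac{\|G^{-1}\xi\|_W^2-\|b\xi\|_W^2}{\|G^{-1}\xi\|_W+\|b\xi\|_W}\ge\frac{\|\xi\|}{4\|P\|^{1/2}} .
\]
So $\|D(z)^{-1}W^{-1/2}\|\le4\|P\|^{1/2}$. The same holds at $\bar z$, with the same $W$ and $P$. Inverting \eqref{factor}, we find
\[
Q(z)=\big(D(z)^{-1}W^{-1/2}\big)\big(W^{1/2}G^{-1}W^{1/2}\big)\big(D(\bar z)^{-1}W^{-1/2}\big)^* .
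\]
By \eqref{P}, the middle factor has norm at most $\|P\|^{1/2}\|W\|^{1/2}$.
\end{proof}

\paragraph{Proof of Proposition \ref{gap}.}
The bound of Lemma~\ref{apriori} is crude, and we improve it by subharmonicity. Let $\lambda$ be real with $\dist(\lambda,\Sigma)>t$. Set $x=\kappa/t^2$ and $q=e+\sigma/t$, so that $x\le x\log q\le1/100$. In a neighborhood of the disc $|z-\lambda|\le t/2$ we have $\|W\|\le4/t^2$. So Lemma~\ref{apriori} applies there, $Q$ is analytic, and
\begin{equation}\label{crude}
\|K(z)\|\le2xt,\qquad t\|Q(z)\|\le256\,q^3 .
\end{equation}
Consider a point $z=\lambda+\frac t2e^{i\phi}$ of the boundary circle. If $|\sin\phi|\ge8x$, then $\|K(z)\|\le|\im z|/2$. As $A+b+b^*$ is self-adjoint, this implies
\[
t\|Q(z)\|\le\frac{2t}{|\im z|}=\frac4{|\sin\phi|}.
\]
The other angles form a proportion $\frac2\pi\arcsin(8x)\le8x$ of the circle, and for them we use \eqref{crude}. For unit vectors $\xi,\zeta$, the function $\log|\langle\xi,Q(z)\zeta\rangle|$ is subharmonic. The mean of $-\log|\sin\phi|$ is $\log2$. Therefore
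\[
\log\big(t\|Q(\lambda)\|\big)\le\log8+8x\log(256q^3)\le\log8+1 .
\]
It follows that $\|Q(\lambda)\|\|K(\lambda)\|\le16ex<1$. Hence $\lambda-A-b-b^*=Q(\lambda)^{-1}-K(\lambda)$ is invertible. $\square$

\section{The reverse inclusion}\label{sec:rev}

We now prove Theorem~\ref{reverse}. Fix $\lambda\in\Sigma$ and put
\[
\eta=\frac1{16(1+4\delta^{-2})^2},\qquad z=\lambda+i\eta .
\]

\medskip\noindent\textit{First step: the free model has some mass near $\lambda$.}
Apply Lemma~\ref{apriori} with $b=\ell$ and $\kappa=0$. Then $Q(z)=(z-\Xf)^{-1}$ has norm $1/\eta$. Since $\sigma\le1$, we get $1/\eta\le16(1+\|W\|)^2$, that is $\|W\|\ge4\delta^{-2}$. So there is a unit vector $u\in\C^d$ with
\[
-\im\langle u,Gu\rangle\ge4\eta\delta^{-2}.
\]
Let $F=u^*(z-X)^{-1}u$. On the event $\dist(\lambda,\spec(X))>\delta$ we have $-\im F\le\eta\delta^{-2}$, and thus $|F-\langle u,Gu\rangle|\ge3\eta\delta^{-2}$. By Chebyshev's inequality it is enough to prove that
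\begin{equation}\label{iso}
\|F-\langle u,Gu\rangle\|_{L^2}\le\eta\delta .
\end{equation}

\medskip\noindent\textit{Second step: an approximate resolvent.}
Let $n$ be an integer, to be chosen, and assume that $n\nu^2\le\eta^2/2$. Define $\xi_j=(Gc)^jGu\in\HH_j$ and $\xi=\sum_{j=0}^n\xi_j$. By \eqref{P} we have $G^*PG=W$. Together with Proposition~\ref{closing}(b), this gives for $j<n$
\[
\langle\xi_{j+1},P\xi_{j+1}\rangle=\langle\xi_j,c^*Wc\,\xi_j\rangle\le\langle\xi_j,(P-\tfrac12)\xi_j\rangle\le\varrho^2\langle\xi_j,P\xi_j\rangle,
\]
where $\varrho^2=1-\frac1{2(1+\eta^{-2})}$. As $P\ge I$ and $\langle\xi_0,P\xi_0\rangle=\langle u,Wu\rangle\le\eta^{-2}$, we deduce that $\|\xi_j\|\le\varrho^j/\eta$ for $j\le n$.

Now use \eqref{mde} and the relations $G^{-1}\xi_0=u$, $G^{-1}\xi_{j+1}=c\xi_j$ and $c^*\xi_0=0$. They yield
\[
(z-X)\xi-u=(S(G)-c)\xi_n-\sum_{j<n}\big(c^*Gc-S(G)\big)\xi_j-\Lambda\xi .
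\]
We have $\|S(G)\|\le1/\eta$, $\|c\xi_n\|\le2\|\xi_n\|$, $\|\xi\|\le\sqrt{n+1}/\eta$ and $\|(z-X)^{-1}\|\le1/\eta$. Therefore
\[
\|\xi-(z-X)^{-1}u\|\le\eta^{-2}\Big[(2+\eta^{-1})\varrho^n+n\sqrt{n+1}\,\big(\nu^2\eta^{-1}+R\big)\Big].
\]
Finally $u^*\xi-\langle u,Gu\rangle=\sum_{j<n}(G^*u)^*c\xi_j$. By Proposition~\ref{closing}(c), this function has $L^2$ norm at most $n^{3/2}v\eta^{-2}$.

Choose $n$ so large that the term containing $\varrho^n$ is at most $\eta\delta/2$. Then choose $\gamma$ so small that $n\nu^2\le\eta^2/2$ and that the other terms add up to at most $\eta\delta/2$. Both choices depend only on $\delta$, and \eqref{iso} follows. $\square$

\section{Rank one deformations and polynomials}\label{sec:cor}

\paragraph{Proof of Corollary \ref{twosided}.}
For (a), apply Theorem~\ref{main} with $s=2\log d$, and Theorem~\ref{reverse} with $\lambda=\max\Sigma$. If $\|A\|$ is bounded, then for each $\epsilon>0$ the set $\Sigma$ has an $\epsilon$-net of bounded cardinality. We apply Theorem~\ref{reverse} at each point of this net.

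For (b), let $\vartheta=\max(\theta,1)$. It is enough to check that
\[
\vartheta+1/\vartheta\le\max\Sigma\le\vartheta+1/\vartheta+2v\qquad\text{when }v\le1 .
\]
An estimate of this kind appears in \cite{BCSvH}; we give the short argument. As $\ell^*\ell=I$, the vectors $\ell^j(u\otimes\Omega)$, $j\ge0$, are orthonormal. The compression of $\Xf$ to their span dominates the Jacobi matrix with off-diagonal entries $1$ and diagonal $(\theta,0,0,\dots)$. The top of the spectrum of this matrix is $\vartheta+1/\vartheta$.

Conversely, for every positive definite matrix $M$, expanding $|M^{1/2}-M^{-1/2}\ell|^2\ge0$ shows that $\ell+\ell^*\le M+S(M^{-1})$. Take $M=\vartheta I-(\vartheta-v)uu^*$. Then $A+M\le\vartheta+v$ and $M^{-1}\le\vartheta^{-1}+v^{-1}uu^*$. Since $S(I)=I$, and $S(uu^*)\le v^2$ by \eqref{v}, the upper bound follows. $\square$

\paragraph{Proof of Corollary \ref{strong}.}
We use the linearization theorem \cite[Theorem 2.2]{HT}. It concerns self-adjoint $r$-tuples $x$ and $y$ in two unital $C^*$-algebras. If
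\[
\spec\Big(a_0\otimes1+\sum_ja_j\otimes y_j\Big)\subset\spec\Big(a_0\otimes1+\sum_ja_j\otimes x_j\Big)
\]
for all Hermitian matrices $a_0,\dots,a_r$ of any common size, then $\|P(y)\|\le\|P(x)\|$ for all polynomials $P$.

Fix such matrices and let $X=a_0\otimes I+\sum_ja_j\otimes Y_j$. This is a model of type (i)--(iii). Its parameter $\sigma$ is bounded, and its parameters $v$ and $R$ are at most a constant times the largest of those of the $Y_j$. Its free model is $a_0+b+b^*$ with $b=\sum_ja_j\otimes L_j$, where $L_j$ is the operator $\ell$ attached to $Y_j$. As $\E Y_j^2=I$, we have $L_j^*L_{j'}=\delta_{jj'}$. So $b^*Mb=\sum_ja_jMa_j$ for every matrix $M$ of the size of the $a_j$. Proposition~\ref{gap} with $\kappa=0$ then shows that $\Sigma$ is contained in the spectrum of $a_0\otimes1+\sum_ja_j\otimes s_j$.

By Theorem~\ref{main} with $s=3\log d$ and the Borel--Cantelli lemma, almost surely every limit point of eigenvalues of $X$ lies in this spectrum, and $\|X\|$ is bounded. This holds simultaneously for all $a_j$ with rational real and imaginary parts, hence for all $a_j$ by continuity. It remains to apply the linearization theorem with $x_j=s_j$ and with $y_j$ the class of the sequence $Y_j$ in $\prod_dM_d(\C)/\bigoplus_dM_d(\C)$. $\square$

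\section{Optimality of the logarithms}\label{sec:sharp}

In both examples $A=0$, and $Y$ is block diagonal with $d/q$ independent blocks of size $q$, where $d$ and $q$ are powers of $2$. In both, $\E Y^2=I$ and $v^2=1/q$. Thus $\sigma=1$ and $\Sigma\subset[-2,2]$.

\paragraph{The condition on $v$.}
Take GUE blocks with entries of variance $1/q$. The $d$ diagonal entries are independent Gaussian variables of variance $v^2$. So $\lambda_{\max}(Y)\ge v\sqrt{\log d}$ with probability tending to $1$. Given any function $1\le\omega(d)=o(\sqrt{\log d})$, choose $\omega(d)^2\ll q\ll\log d$. Then $v\,\omega(d)\to0$, whereas $\lambda_{\max}(Y)\to\infty$ in probability.

\paragraph{The condition on $R$.}
Fix $a\in(1/2,1)$. Let $(\log d)^2\le q<2(\log d)^2$, $N_0=\lceil(\log d)^{2a}\rceil$ and $R=N_0^{-1/2}$. The $q^2$ tensor products of Pauli matrices are Hermitian and unitary, form an orthogonal basis of $M_q(\C)$, and include the identity. Let each block be a sum of $N_0$ independent terms $\pm RU$, where the sign is uniform and $U$ is uniform in this basis. Put
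\[
j=\Big\lfloor\frac{\log d}{5\log(2q^2)}\Big\rfloor\le N_0 .
\]
In a given block, the first $j$ terms are all equal to $RI$ with probability $(2q^2)^{-j}\ge d^{-1/5}$. By symmetry, the sum of the other terms has a nonnegative eigenvalue with probability at least $1/2$. There are $d/q$ independent blocks. So, with probability tending to $1$,
\[
\lambda_{\max}(Y)\ge jR\ge\frac{R\log d}{C\log\log d}\longrightarrow\infty .
\]
On the other hand $v\sqrt{\log d}\to0$, and $R(\log d)^{a'}\to0$ for every $a'<a$. Hence $R\log d$ cannot be replaced in \eqref{hyp} by $R(\log d)^{a'}$ for any $a'<1$.

\end{document}
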